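\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,paralist}
\usepackage[T1]{fontenc}
\usepackage[margin=.9in]{geometry}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dimh}{\dim_{_{\rm H}}}
\newcommand{\dimp}{\dim_{_{\rm P}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{\bf Multifractality and anomalous scaling for\\ the stochastic porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u$ solve $\dot u=\frac12(|u|^{m-1}u)''+\xi$ on $(0,\infty)\times\R$, starting from a constant, where $\xi$ is space-time white noise. When $m=1$, the solution is known to be multifractal at the level of logarithmic corrections. We prove that when $m>1$ it is multifractal at the level of exponents, as in the theory of turbulence. There is a number $\kappa(m)\in(0,1)$ such that the $q$th moment of a spatial increment scales with exponent $\min\{q/2,\ q/(m+1)+\kappa(m)\}$. The pointwise H\"older exponent of $u(t)$ is $1/(m+1)$ on a set of Hausdorff dimension $1-\kappa(m)$ and $1/2$ everywhere else. In particular, the Frisch--Parisi formula holds.

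Multiscaling of this form was predicted by Bernard, Fedorenko, Le Doussal, and Rosso, with $\kappa(m)=m/(m+1)$. We show that this value is incorrect for all $m>1$ close to $1$. In fact, $\kappa(m)=\frac12-\frac14J(m-1)+o(m-1)$, where $J\approx0.20$ is an explicit Gaussian integral.\\

\noindent{\it Keywords:} Stochastic porous medium equation, multifractals, anomalous scaling, structure functions, Hausdorff dimension.\\

\noindent{\it AMS 2020 subject classification:} Primary 60H15; Secondary 60G17, 35K65, 28A80.
\end{abstract}

\section{Introduction}

Let $m\ge1$ and $u_0\in\R$ be fixed, let $\xi$ denote space-time white noise, and consider the stochastic porous medium equation
\begin{equation}\label{SPME}\left[\begin{split}
&\dot u=\tfrac12\left(|u|^{m-1}u\right)''+\xi\quad\text{on }(0,\infty)\times\R,\\
&u(0)\equiv u_0.
\end{split}\right.\end{equation}

When $m=1$ this is the stochastic heat equation. For that equation, and also when $\xi$ is replaced by $\sigma(u)\xi$, Huang and Khoshnevisan \cite{HK} found a local multifractal structure. They computed the dimension of the set of $x$ at which $u(\eps,x)-u_0$ reaches $c\,\eps^{1/4}\sqrt{\log(1/\eps)}$ for arbitrarily small $\eps$, and the answer varies with $c$. Exceptionally flat and slow points were studied later in \cite{KKM,KL}, and large-scale counterparts appear in \cite{KKX1,KKX2}. In these local results the solution is close to a multiple of a Gaussian field, and the exceptional points differ from the typical ones by logarithmic factors.

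The multifractality of the physics literature is a statement about powers. Fix $t>0$ and, when the limits exist, define
\[
\zeta(q):=\lim_{r\downarrow0}\frac{\log\E\left(|u(t,x+r)-u(t,x)|^q\right)}{\log r},
\qquad
\mathfrak h(x):=\lim_{r\downarrow0}\frac{\log\osc_{[x-r,x+r]}u(t)}{\log r}.
\]
One speaks of \emph{multiscaling} when $\zeta$ is not linear. Frisch and Parisi \cite{FP} proposed that multiscaling comes from the coexistence of different H\"older exponents, through the formula
\begin{equation}\label{FP}
\zeta(q)=\inf_h\big[\,qh+1-\dimh\{x:\mathfrak h(x)=h\}\,\big],
\end{equation}
the infimum being over the values that $\mathfrak h$ takes. Here and below, $\dimh$ and $\dimp$ stand for Hausdorff and packing dimension \cite{Mattila}. Different H\"older exponents are known to coexist for equations whose noise has jumps; see Mytnik and Wachtel \cite{MW}. We ask whether a nonlinear parabolic equation can produce this picture out of Gaussian white noise.

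Bernard, Fedorenko, Le Doussal, and Rosso \cite{BFLR} predicted that \eqref{SPME} exhibits multiscaling when $m>1$; see also \cite[Ch.~3]{Bernard}. They model $x\mapsto u(t,x)$ by a martingale whose variance per unit length is the reciprocal of the local diffusivity. In that model $|u|^{(m+1)/2}$ is a Bessel process, up to a constant, and one finds that
\begin{equation}\label{Bessel}
\P\{|u(t,x)|\le\eps\}\approx\eps^m\quad\text{and}\quad
\zeta(q)=\min\left\{\frac q2\,,\ \frac q{m+1}+\frac m{m+1}\right\}.
\end{equation}
Our first theorem establishes multiscaling for every $m>1$ and identifies the geometry behind it.

\begin{theorem}\label{th:main}
For every $m>1$ there exists $\kappa=\kappa(m)\in(0,1)$ such that the following hold for all $t>0$ and $u_0\in\R$:
\begin{compactenum}[\rm(a)]
\item $\P\{|u(t,x)|\le\eps\}=\eps^{(m+1)\kappa+o(1)}$ as $\eps\downarrow0$;
\item For every $q>0$,
\[
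\zeta(q)=\min\left\{\frac q2\,,\ \frac q{m+1}+\kappa\right\};
\]
\item Let $\mathscr Z:=\{x\in\R:u(t,x)=0\}$. With probability one, $\mathfrak h(x)=1/(m+1)$ for every $x\in\mathscr Z$, $\mathfrak h(x)=1/2$ for every $x\notin\mathscr Z$, and
\[
\dimh\mathscr Z=\dimp\mathscr Z=1-\kappa.
\]
\end{compactenum}
In particular, $\zeta$ is not linear and \eqref{FP} holds.
\end{theorem}

Thus the spectrum of singularities has exactly two points. The exponent $1/(m+1)$ can be guessed by dimensional analysis, but $\kappa$ cannot. Our second theorem computes $\kappa$ to first order in $m-1$.

\begin{theorem}\label{th:exp}
Let $G$ be a standard normal random variable and $\psi(y):=\E|y-G|$. Then
\[
\kappa(m)=\frac12-\frac J4\,(m-1)+o(m-1)\quad\text{as }m\downarrow1,
\qquad\text{where}\quad J:=\E\left[\left(\frac{\psi'(G)}{\psi(G)}\right)^2\right]>0.
\]
\end{theorem}

Numerically, $J\approx0.20$. Since $m/(m+1)>1/2$, both assertions in \eqref{Bessel} fail for \eqref{SPME} whenever $m-1$ is small and positive. The Bessel model makes the zero set thinner than that of Brownian motion, whereas for these $m$ it is thicker. We do not know the value of $\kappa(m)$ for any given $m>1$. We also make no claim about the lattice equation that is simulated in \cite{BFLR}, whose flux is not a discrete gradient.

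On a bounded interval, \eqref{SPME} is well posed by the theory of monotone operators \cite{BDR}. Dareiotis, Gerencs\'er, and Gess \cite{DGG} obtained spatial Sobolev regularity of every order below $1/(m+1)$, even for multiplicative noise. Otto and Weber \cite{OW} proved H\"older estimates in the uniformly parabolic case, and Tempelmayr and Weber \cite{TW} treat degenerate equations whose noise vanishes with the diffusivity. In \eqref{SPME} the noise acts at full strength where the diffusivity vanishes. Near a zero the equation is invariant under magnification, so the local linearization used in \cite{HK} is not available.

Section \ref{sec:det} contains pathwise estimates. In Section \ref{sec:small} a local coupling shows that the probability of a small value is nearly multiplicative across scales, and this produces $\kappa$. Section \ref{sec:nu} constructs an infinite measure that is nearly stationary and nearly homogeneous. That measure yields $0<\kappa<1$, as well as an identity for $\kappa$. The two theorems are proved in Sections \ref{sec:main} and \ref{sec:exp}.

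Finally, let us say what we mean by a solution. Write $\varphi(v):=\frac12|v|^{m-1}v$ and $a:=1/(m+\frac12)$. We require that $u$ be continuous for $t>0$, that $|u(t,x)|/(1+|x|^a)$ be bounded on bounded time intervals, and that
\[
\langle u(t),\chi\rangle=\langle u(0),\chi\rangle+\int_0^t\langle\varphi(u(s)),\chi''\rangle\,\d s+\int_{(0,t)\times\R}\chi(y)\,\xi(\d s\,\d y)
\]
for all $t>0$ and $\chi\in C_c^\infty(\R)$. Existence and uniqueness are part of Proposition \ref{pr:exist}.

\section{The case of a non-random forcing}\label{sec:det}

Fix $m_0\ge2$. In this section $1\le m\le m_0$, and all constants are uniform in $m$. The letters $c,C$ denote positive constants that may change from line to line. Set
\[
\alpha:=\frac1{m+1},\qquad V(v):=|v|^{(m-1)/2}v,\qquad Q_A:=[-A^{m+2},0]\times[-A^{1/a},A^{1/a}].
\]
Note that $\alpha<a<1/m$. If $b:=|v|\vee|w|$, then
\begin{equation}\label{elem}
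|V(v)-V(w)|\asymp b^{(m-1)/2}|v-w|,\qquad|\varphi(v)-\varphi(w)|\asymp b^{m-1}|v-w|.
\end{equation}
In particular, $|v-w|\lesssim|V(v)-V(w)|^{2\alpha}$.

A \emph{forcing} is a distribution $\xi=\partial_t\partial_xW$, where $W$ is continuous. We write $\xi(R)$ for the increment of $W$ over a rectangle $R$, and $|R|$ for the area of $R$. The restriction of $\xi$ to a strip $S$ is given by $(\xi\1_S)(R):=\xi(R\cap S)$. For $\frac13<H<\frac12$ let
\[
[\xi]_{H,Q}:=\sup_{R\subset Q}|\xi(R)|/|R|^H.
\]
We study distributional solutions of $\dot u=\varphi(u)''+\xi$. If $\rho^2=\tau A^{m-1}$, then
\begin{equation}\label{scale}
A^{-1}u(t_0+\tau t,\,x_0+\rho x)\quad\text{is a solution with forcing}\quad\tilde\xi(\tilde R)=\frac{\xi(R)}{A\rho},
\end{equation}
where $R$ is the image of $\tilde R$ under the change of variables.

Fix a smooth probability density supported in $[-1,1]$, and let $\chi_r$ be its rescaling to an interval $I$ of radius $r$. Testing the equation with $\chi_r$ gives
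\begin{equation}\label{avg}
|\langle u(t)-u(s),\chi_r\rangle|\lesssim\frac{t-s}{r^2}\sup_{s\le s'\le t}\osc_I\varphi(u(s'))+[\xi]_{H,[s,t]\times I}\,(t-s)^Hr^{H-1}.
\end{equation}

\subsection{Local estimates}

The first lemma is proved by Bernstein's method, which is classical for this equation \cite{Vazquez}. We give the details because we need solutions that change sign, and constants that stay bounded as $m\downarrow1$.

\begin{lemma}\label{lem:Bern}
Let $u$ be a continuous solution on $Q_1$ with $\xi=0$ and $|u|\le1$. Then $|\varphi(u)'|\le C$ on $\frac34Q_1$, and $|u(t,x)-u(0,0)|\lesssim|x|^{1/m}+|t|^{1/(m+1)}$ on $\frac12Q_1$.
\end{lemma}

\begin{proof}
Let $\varphi_\eps$ be odd, with $\varphi_\eps'(v)=\frac m2(\eps+v^2)^{(m-1)/2}$. Take data on the parabolic boundary of $Q_1$ that are smooth, bounded by $1$, constant near the two corners, and converge uniformly to those of $u$ as $\eps\downarrow0$. Let $u_\eps$ be the corresponding smooth solution of $\dot u_\eps=\varphi_\eps(u_\eps)''$; see \cite[Ch.~V]{LSU}. Put $w:=u-u_\eps$, $h:=\varphi(u)-\varphi_\eps(u_\eps)$, and $Y(t):=\int_{-1}^th\,\d s$. Then $Y''=w-w(-1)$, so $Y'$ is bounded and
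\[
\iint_{Q_1}h\,[w-w(-1)]=-\frac12\int_{-1}^1Y'(0,x)^2\,\d x+\int_{-1}^0\big[hY'\big]_{x=-1}^{x=1}\,\d t\le o(1).
\]
Because $\varphi$ is strictly increasing, $u_\eps\to u$ in measure.

The function $p:=\varphi_\eps(u_\eps)$ solves $\dot p=D(p)p''$, where $D$ is even, bounded on the range of $p$, and nondecreasing in $|p|$. Let $b:=1+|D'|$ and $k(p):=D(p)^{-1}\int_0^pb$. Since $|p|\le D(p)$, we have $|k|\le2$. Let $\eta\ge0$ be smooth, equal to $1$ on $\frac34Q_1$ and to $0$ near the parabolic boundary. Put $q:=p'$ and $\mathcal L:=\partial_t-D\partial_x^2$. Then $\mathcal L\log|q|=D(q'/q)^2+D'q'$ wherever $q\ne0$. At a positive maximum of $\eta|q|\exp(\delta\int_0^pk)$ we have $q'/q=-\delta kq-\eta'/\eta$, and therefore
\begin{align*}
0&\le D\left(\delta kq+\frac{\eta'}\eta\right)^2-\delta(Dk)'q^2-D'q\,\frac{\eta'}\eta+\mathcal L\log\eta\\
&\le-(\delta b-C\delta^2)q^2+\frac{Cb|q|}\eta+\frac C{\eta^2}.
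\end{align*}
For a small fixed $\delta$ this gives $\eta|q|\le C$. The first assertion follows upon letting $\eps\downarrow0$. The second follows from the first and \eqref{avg}, with $r\asymp|t|^{m/(m+1)}$.
\end{proof}

Call a continuous solution \emph{$H$-regular} if $V(u)$ is H\"older continuous of order $3H-1$ in $x$, locally uniformly in $(t,x)$. The next result makes this qualitative property quantitative. The proof is a blow-up argument in the manner of Simon \cite{Simon}.

\begin{proposition}\label{pr:holder}
Let $u$ be an $H$-regular solution on $Q_1$ with $|u|\le1$ and $[\xi]_{H,Q_1}\le1$. Then on $\frac12Q_1$, with constants that depend only on $H$ and $m_0$,
\[
|V(u(t,x))-V(u(t,y))|\le C|x-y|^{3H-1},\qquad|u(t,x)-u(s,y)|\le C(|t-s|+|x-y|)^c.
\]
\end{proposition}

\begin{proof}
Put $\gamma:=3H-1<\frac12$ and $d(t,x,y):=\min\{1+t,1-|x|,1-|y|\}$. By \eqref{avg}, it suffices to bound the finite number
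\[
S:=\sup_{t,x,y}\ d(t,x,y)^\gamma\,\frac{|V(u(t,x))-V(u(t,y))|}{|x-y|^\gamma}.
\]
Suppose that $S\to\infty$ along a sequence of solutions and exponents $m$. Choose $(t,x,x+r)$, with $r>0$, at which half of the supremum is exceeded. Let $E\le2$ be the absolute value of the increment of $V(u)$ there. Then $r/d\to0$ and $r^\gamma/E\to0$. Define
\[
B:=|u(t,x)|\vee E^{2\alpha},\qquad\tau:=r^2B^{1-m},\qquad b:=u(t,x)/B,\qquad e:=EB^{-(m+1)/2}.
\]
We have $B\le2$ and $|b|\vee e=1$. Eventually $B^{m-1}\ge r^{2\gamma}\ge r$, so that $\tau\le r$. Write
\[
\hat u(s,y):=B^{-1}u(t+\tau s,x+ry)=b+e\,w(s,y),
\]
and let $\tilde\varphi(v):=[\varphi(b+ev)-\varphi(b)]/e$ and $\tilde V(v):=[V(b+ev)-V(b)]/e$. Then $\dot w=\tilde\varphi(w)''+\tilde\xi$, and the seminorm of $\tilde\xi$ is at most $(\tau r)^H/(eBr)\lesssim r^\gamma/E\to0$. Moreover,
\begin{equation}\label{norml}
w(0,0)=0,\qquad|\tilde V(w(0,1))|=1,\qquad|\tilde V(w(s,y))-\tilde V(w(s,y'))|\le3|y-y'|^\gamma,
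\end{equation}
where the last bound holds eventually on each compact subset of $(-\infty,0]\times\R$. Pass to a subsequence along which $m$, $b$, and $e$ converge. Then $\tilde\varphi$ and $\tilde V$ converge locally uniformly to increasing homeomorphisms of $\R$, and so does $\tilde V^{-1}$. The limits are linear if $e\to0$, since $|b|\to1$ in that case.

Fix $R\ge1$ and put $A:=R^{2\alpha\gamma}$. By \eqref{elem} and \eqref{norml}, $\osc_{[-R,R]}\hat u(s)\lesssim A$. Also $|\hat u(0,0)|\le1$. By \eqref{avg}, as long as $|\hat u|\lesssim A$, the average $\langle\hat u(s),\chi_R\rangle$ differs from its value at $s=0$ by at most $C|s|A^m/R^2+o(1)$. A continuity argument shows that eventually
\begin{equation}\label{ancient}
|\hat u|\le CA\quad\text{on }[-cR^2A^{1-m},0]\times[-R,R],
\end{equation}
with $c$ and $C$ independent of $R$. These rectangles exhaust the half-plane.

By \eqref{elem}, \eqref{norml}, and \eqref{ancient}, the spatial oscillation of $\tilde\varphi(w)$ is locally bounded. The analogue of \eqref{avg} for $w$ shows that the local averages of $w$ are equicontinuous in time. Together with \eqref{norml}, this makes $w$ locally bounded and equicontinuous. We pass to a limit, which solves an unforced equation and satisfies \eqref{norml} and \eqref{ancient}.

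If $\lim e=0$, then $w$ solves a heat equation. Its spatial increments are bounded ancient solutions, hence constants. So $w(0)$ is affine, and then constant by the H\"older bound. If $\lim e>0$, then \eqref{scale}, \eqref{ancient}, and Lemma \ref{lem:Bern} give $|\varphi(\hat u(0))'|\lesssim A^m/R$ on $[-cR,cR]$. Since $2\alpha\gamma m<1$, we may let $R\to\infty$ to see again that $w(0)$ is constant. In either case \eqref{norml} is contradicted.
\end{proof}

If $|u|$ and $[\xi]_H$ are bounded by $A\ge1$ on a rectangle, then \eqref{scale} with a small $\rho$ brings us to the setting of Proposition \ref{pr:holder}. Thus, away from the parabolic boundary of that rectangle, the two H\"older constants are at most $CA^C$.

From now on,
\[
N:=16(m_0+2),\qquad H_0:=\frac12-\frac1N,\qquad\K(\xi):=\sup_{A\ge1}A^{-1/4}[\xi]_{H_0,Q_A}.
\]
The following says that one small value of $u$ controls $u$ at all larger scales.

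\begin{proposition}\label{pr:growth}
Let $u$ be an $H_0$-regular solution on $(-\infty,0]\times\R$ such that $\sup_{Q_A}|u|\le A$ for all sufficiently large $A$. Suppose that $\ell\ge1$ and that $|u|\le\ell$ at some point of $Q_\ell$. Then, for every $A\ge C(\ell+\K(\xi)^N)$,
\[
\sup_{Q_A}|u|\le A\qquad\text{and}\qquad|u(0,x)-u(0,y)|\lesssim A^{1-c}|x-y|^c\quad\text{for }|x|,|y|\le\tfrac12A^{1/a}.
\]
\end{proposition}

\begin{proof}
An unforced solution that is bounded by $1$ on $Q_1$ and vanishes at the origin is bounded by $C\theta^{1+1/(2m)}$ on $Q_\theta$, thanks to Lemma \ref{lem:Bern}. Fix a small $\theta$ for which this is at most $\theta/2$. By Proposition \ref{pr:holder} and compactness, there exists $\delta\in(0,1)$ with the following property. If an $H_0$-regular solution is bounded by $1$ on $Q_1$, is bounded by $\delta$ at some point of $Q_\delta$, and has $[\xi]_{H_0,Q_1}\le\delta$, then it is bounded by $\theta$ on $Q_\theta$.

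The scaling \eqref{scale} with $\tau=A^{m+2}$ and $\rho=A^{1/a}$ carries $Q_{sA}$ to $Q_s$ for all $s>0$. The new forcing has seminorm on $Q_1$ at most
\[
\K(\xi)A^{1/4}(\tau\rho)^{H_0}/(A\rho)=\K(\xi)A^{-(2m+5/2)/N}.
\]
Hence, for $A\ge C(\ell+\K(\xi)^N)$, the bound $\sup_{Q_A}|u|\le A$ implies the same bound with $\theta A$ in place of $A$. Start at $\theta^{-k}A$ with $k$ large and descend to obtain the first assertion. The second is Proposition \ref{pr:holder}, rescaled.
\end{proof}

\subsection{Existence and comparison}

Let $\D_M$ denote the set of continuous functions $v$ with $|v(x)|\le M(1+|x|^a)$ for all $x$, and let $\eta_0(x):=(1+x^2)^{-2}$.

\begin{proposition}\label{pr:exist}
Let $v\in\D_M$, and let $\xi$ be a forcing on $[-T,0]\times\R$, extended by zero, with $\K(\xi)\le K$.
\begin{compactenum}[\rm(i)]
\item There is a unique solution with $u(-T)=v$. It satisfies $u(t)\in\D_\Lambda$, where $\Lambda=\Lambda(M,K,T)$. It is $H$-regular for $t>-T$ whenever $[\xi]_H$ is locally finite.
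\item If $v$ is constant, then $u$, extended by that constant to $t<-T$, is $H_0$-regular and satisfies $\sup_{Q_A}|u|\le A$ for all large $A$.
\item Let $\eta\ge0$ be smooth with compact support in $[-T,0]\times\R$. If $u_1,u_2$ are two such solutions and $\xi_1-\xi_2$ is a continuous function $f$ near the support of $\eta$, then
\begin{equation}\label{Kato}
\Big[\int\eta\,(u_1-u_2)^+\Big]_{-T}^t\le\int_{-T}^t\!\int\Big(\dot\eta\,(u_1-u_2)^++\eta''\,(\varphi(u_1)-\varphi(u_2))^++\eta f\varsigma\Big),
\end{equation}
for some measurable $\varsigma$ with $\1_{\{u_1>u_2\}}\le\varsigma\le\1_{\{u_1\ge u_2\}}$.
\end{compactenum}
\end{proposition}

\begin{proof}
\emph{Uniqueness.} We use a weighted form of Oleinik's argument \cite{Vazquez}. Given two solutions, put $w:=u_1-u_2$, $h:=\varphi(u_1)-\varphi(u_2)$, and $Y(t):=\int_{-T}^th\,\d s$. Then $Y''=w$, $|Y'|\lesssim1+|x|$, and $h^2\lesssim(1+|x|)hw$. After a mollification in $x$ we find that
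\[
\frac12\int\eta_0Y'(t)^2=-\int_{-T}^t\!\int(\eta_0hw+\eta_0'hY')\le C\int_{-T}^t\!\int\eta_0(Y')^2.
\]
So $Y'=0$ and $w=0$.

\emph{Smooth data.} Let $\xi$ be smooth with compact support, and let $v$ be smooth and bounded with all of its derivatives. With $\varphi_\eps$ in place of $\varphi$ there is a classical solution $u_\eps$, bounded uniformly in $\eps$ \cite[Ch.~V]{LSU}. If $\Xi:=\int_{-\infty}^x\xi$, then $q:=\varphi_\eps(u_\eps)'+\Xi$ solves $\dot q=(\varphi_\eps'(u_\eps)q')'+\dot\Xi$. The maximum principle bounds $q$ uniformly in $\eps$. By \eqref{avg}, $u_\eps$ converges locally uniformly to a bounded solution for which $\varphi(u)$ is Lipschitz in $x$. This solution is $H$-regular for every $H$. The comparison principle and Kato's inequality \eqref{Kato} hold for classical solutions, and they survive locally uniform limits.

\emph{An a priori bound.} Keep $\xi$ smooth and take $v=\pm8M(1+x^2/(1+x^2/k))^{a/2}$, where $k\ge1$. Extend $u$ to $t<-T$ as $(t+T+1)^+v$. This adds to the forcing a function $f$ with $|f|\le B_0(1+|x|^a)$, where $B_0\ge1$ does not depend on $k$. Let $\tau$ be a large constant and $B:=4\tau B_0$. Because $u$ is bounded, $\Lambda_0:=\sup(|u|-B|x|^a)$ is attained, say at $(t_0,x_0)$. Put $A:=2|u(t_0,x_0)|$ and $\rho:=(\tau A^{m-1})^{1/2}$.

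Suppose that $\Lambda_0$ is very large in terms of $M,K,T,\tau$. Since $a(m-1)<1$, we have $B\rho^a\le A/2$. Consequently the rectangle $[t_0-\tau,t_0]\times[x_0-\rho,x_0+\rho]$ lies in $Q_A$, and on it $|u|\le A$ and $|f|\le A/(4\tau)$. After the scaling \eqref{scale}, the forcing has $H_0$-seminorm at most $\frac12+K\tau A^{-3/4}\le1$. Since $u(t_0-T-1,x_0)=0$, Proposition \ref{pr:holder} yields $\frac12\le C((T+1)/\tau)^c$. This is false if $\tau$ was chosen large enough. Hence $\Lambda_0$ is bounded in terms of $M,K,T$. By comparison, the resulting bound applies to every smooth, compactly supported $v\in\D_{2M}$.

\emph{General data.} Approximate $v$ locally uniformly by such functions. Restrict $\xi$ to $|x|\le n$ and convolve it with a mollifier supported in $(0,1/n)^2$; this at most doubles $\K$. The a priori bound and Proposition \ref{pr:holder} allow us to pass to the limit, which proves (i) and (iii). If $v$ is constant, then we do not alter it. The approximate solutions are bounded, so Proposition \ref{pr:growth} applies to them with $\ell=1+|v|+T$. This gives (ii).
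\end{proof}

Because $a(m-1)<1$, we may take $\eta=\eta_0$ in \eqref{Kato} and use Gronwall's lemma. When $\xi_1-\xi_2=f$ is bounded and continuous, the result is
\begin{equation}\label{L1}
\int\eta_0\,(u_1-u_2)^+(t)\lesssim\int\eta_0\,(u_1-u_2)^+(-T)+\int_{-T}^t\!\int\eta_0f^+\1_{\{u_1\ge u_2\}},
\end{equation}
with a constant that depends on $\Lambda$ and $T$. We also note that compactness and uniqueness make $u(t)$ depend continuously on $m$ and on $v\in\D_M$, in the topology of locally uniform convergence.

\section{The probability of a small value}\label{sec:small}

Now let $\xi$ be white noise. The rectangular increments of the Brownian sheet are H\"older continuous of every order $H<1/2$. By Fernique's theorem and scaling, $\|[\xi]_{H,Q}\|_*\lesssim|Q|^{1/2-H}$, where $\|\cdot\|_*$ is the sub-Gaussian Orlicz norm. Since $|Q_A|^{1/N}\lesssim A^{1/8}$, summation over dyadic $A$ shows that for all $s\ge1$,
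\begin{equation}\label{noise}\begin{split}
&\Big\|\sup_{A\ge s}A^{-1/4}[\xi]_{H_0,Q_A}\Big\|_*\lesssim s^{-1/8},\\
&\|\K(\xi\1_{\{t\le-s\}})\|_*+\|\K(\xi\1_{\{t\ge-1/s\}})\|_*\lesssim s^{-c}.
\end{split}\end{equation}
Restriction to a strip can only decrease $\K$.

It follows that \eqref{SPME} has a unique solution. Uniqueness implies the Markov property. It also implies that $u$ is stationary and ergodic in $x$ when the initial function is constant. By \eqref{scale}, the map
\begin{equation}\label{selfsim}
u\mapsto A^{-1}u(A^{m+3}t,A^{m+1}x)
\end{equation}
preserves the equation and the law of the noise. So it suffices to study $t=1$.

It is convenient to shift time. Under $\P_v$, the solution and the noise live on $[-1,0]\times\R$ and $u(-1)=v$. We write $\K:=\K(\xi)$. When $v$ is constant, Propositions \ref{pr:holder} and \ref{pr:growth} show that for every $\gamma<1/2$,
\begin{equation}\label{moments}
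\sup_{Q_1}|u|+\sup_{-\frac12\le t\le0}\ \sup_{|x|,|y|\le1}\frac{|V(u(t,x))-V(u(t,y))|}{|x-y|^\gamma}\quad\text{has moments of all orders.}
\end{equation}

Our main probabilistic tool compares two initial functions. Wang \cite{Wang} proved global Harnack inequalities for stochastic porous media equations by a coupling and a change of measure. We use the same idea, but couple the solutions only on a rectangle, by a feedback that blows up there.

\begin{lemma}\label{lem:Harnack}
Let $M,R\ge1$, $\eps\in(0,1)$, and $\mathcal B:=[-\frac12,0]\times[-R,R]$. There exist $M'$ and $C$ such that for all $v,w\in\D_M$ and all Borel sets $E\subset C(\mathcal B)$,
\[
\P_v\{u|_{\mathcal B}\in E,\ \K\le M\}\le C\big(\P_w\{u|_{\mathcal B}\in E,\ \K\le M'\}\big)^{1-\eps}.
\]
\end{lemma}

\begin{proof}
Let $h\ge0$ be smooth and vanish exactly on $\mathcal B$. Let $\chi\ge0$ be smooth, compactly supported in $(-1,0]\times\R$, and equal to $1$ near $\mathcal B$. Put $\lambda_n:=\chi\,(h+1/n)^{-3}$ and $\Theta(s):=(-1)\vee s\wedge1$. Let $u$ start from $v$ with forcing $\xi$, and let $u_n$ start from $w$ with forcing
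\[
\xi+f_n,\qquad\text{where }f_n:=-\lambda_n\Theta(u_n-u).
\]
The process $u_n$ exists and is adapted, by Picard iteration and \eqref{L1}.

Let $u^\pm$ start from $\pm M(1+|x|^a)$ with forcing $\xi$. By \eqref{L1}, $u^-\le u\le u^+$. Thus $f_n\le0$ wherever $u_n\ge u^+$, and \eqref{L1} gives $u_n\le u^+$. Likewise $u_n\ge u^-$. On the event $\{\K\le M\}$, therefore, $u$ and $u_n$ are bounded on the support of $\chi$ by a non-random constant that is independent of $n$.

On this event, apply \eqref{Kato} with $\eta=\lambda_n$ to $(u_n,u)$ and to $(u,u_n)$, and add. With $z:=|u_n-u|\wedge1$, we obtain
\[
\iint\lambda_n^2z\le C\iint(|\dot\lambda_n|+|\lambda_n''|)\,z.
\]
Near $\mathcal B$ the derivatives are $O((h+1/n)^{-5})$, while $\lambda_n^2=(h+1/n)^{-6}$. Elsewhere they are bounded. So the right side is at most $\frac12\iint\lambda_n^2z+C$, whence $\iint\lambda_n^2z\le C$. It follows that, on $\{\K\le M\}$,
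\[
\|f_n\|_{L^2}\le C,\qquad\K(\xi+f_n)\le M',\qquad u_n\to u\ \text{ in }L^1(\mathcal B).
\]
The second bound comes from the first and the Cauchy--Schwarz inequality.

By Girsanov's theorem, $\xi+f_n$ is a white noise under the measure $\tilde\P$ with density $\exp(-\int f_n\,\d\xi-\frac12\|f_n\|_{L^2}^2)$. The bound on $\|f_n\|_{L^2}$ implies that $\tilde\E[(\d\P/\d\tilde\P)^{1/\eps};\K\le M]\le C$. For continuous $\Psi:L^1(\mathcal B)\to[0,1]$, H\"older's inequality yields
\[
\E[\Psi(u_n);\K\le M]\le C\big(\E_w[\Psi(u);\K\le M']\big)^{1-\eps}.
\]
Let $n\to\infty$, and then approximate the indicator of $E$. This is possible because Borel subsets of $C(\mathcal B)$ are Borel in $L^1(\mathcal B)$.
\end{proof}

\subsection{Upper bounds}

Put $\tau_k:=2^{-(m+3)k}$ and $\rho_k:=2^{-(m+1)k}$. Let $u^k(t,x):=2^ku(\tau_kt,\rho_kx)$, let $\xi^k$ be the forcing of $u^k$, and write $v_k:=u^k(-1)$. For integers $L\ge1$ define
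\[
K_L:=\K(\xi\1_{\{-1\le t\le-\tau_L\}}),\qquad\beta_M(L):=\sup_{v\in\D_M}\P_v\{K_L\le M,\ v_L\in\D_M\}.
\]
The noise after time $-\tau_L$ is independent of the past. Hence, for every event $E$ that is determined by time $-\tau_L$,
\begin{equation}\label{KL}
\P_v(E\cap\{K_L\le M\})\le2\,\P_v(E\cap\{\K\le M+C\}).
\end{equation}

\begin{lemma}\label{lem:chain}
Let $0<\eps<1/4$. If $M$ is large enough, then for all constant $v$ and all $L\ge1$,
\[
\liminf_{n\to\infty}\frac{-\log_2\P_v\{|u(0,0)|\le2^{-n}\}}n\ge\min\left\{\frac1\eps\,,\ \frac{(1-2\eps)\log_2(1/\beta_M(L))-1}L\right\}.
\]
\end{lemma}

\begin{proof}
Let $\xi_j$ be the restriction of $\xi$ to $-\tau_j\le t\le-\tau_{j+1}$, and let $\xi_j^k$ be its rescaling by the map $\xi\mapsto\xi^k$. By \eqref{noise}, $\|\K(\xi_j^k)\|_*\lesssim2^{-c|j-k|}$. The sums $\sum_{k=0}^n\K(\xi_j^k)$, $j\ge0$, are independent and have norms $O(2^{-c(j-n)^+})$. Therefore
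\[
\E\exp\sum_{k=0}^n\K(\xi^k)\le\e^{C(n+1)}.
\]
Call $k$ \emph{good} if $\K(\xi^k)\le M_0$. If $M_0$ is large, then outside an event of probability $O(2^{-n/\eps})$, all but $\eps n$ of the indices $0,\dots,n$ are good.

If $|u(0,0)|\le2^{-n}$ and $k\le n$ is good, then Proposition \ref{pr:growth}, applied to $u^k$ with $\ell=1$, shows that $v_k\in\D_M$. Here $M$ is any number at least $M_0+C(1+M_0^N)$. If $k+L\le n$ is good as well, then the event
\[
E_k:=\big\{v_k\in\D_M,\ v_{k+L}\in\D_M,\ \K(\xi^k\1_{\{-1\le t\le-\tau_L\}})\le M\big\}
\]
occurs. Some residue class modulo $L$ contains at least $(1-2\eps)n/L-1$ such indices $k$. The event $E_k$ is determined by time $-\tau_{k+L}$, and its conditional probability given the past at time $-\tau_k$ is at most $\beta_M(L)$. Summing over residue classes and their subsets, we get
\[
\P_v\{|u(0,0)|\le2^{-n}\}\lesssim2^{-n/\eps}+L\,2^{n/L}\beta_M(L)^{(1-2\eps)n/L-1}.\qedhere
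\]
\end{proof}

Let $\Pi(s):=\P_0\{|u(0,0)|\le s\}$.

\begin{proposition}\label{pr:theta}
The limit $\vartheta:=\lim_{s\downarrow0}\log\Pi(s)/\log s$ exists and lies in $[0,m+1]$. For every constant $v$, $\P_v\{|u(0,0)|\le s\}\le s^{\vartheta+o(1)}$ as $s\downarrow0$.
\end{proposition}

\begin{proof}
Let $\vartheta\in[0,\infty]$ denote the upper limit. By \eqref{KL}, Lemma \ref{lem:Harnack} with $w=0$, and \eqref{selfsim},
\[
\beta_M(L)\le C\,\Pi(2M2^{-L})^{1-\eps},
\]
where $C$ does not depend on $L$. Insert this into Lemma \ref{lem:chain}, let $L\to\infty$ along a sequence that realizes $\vartheta$, and then let $\eps\downarrow0$. We find that the lower limit is at least $\vartheta$ for every constant $v$. The case $v=0$ shows that the limit exists.

Under $\P_0$, the events $\{u(0,x)>0\ \forall x\}$ and $\{u(0,x)<0\ \forall x\}$ are disjoint, shift invariant, and equally likely. By ergodicity they are null. So $u(0)$ has a zero in $[0,1]$ with positive probability. On the other hand, \eqref{elem} and \eqref{moments} imply that for all $q,\eps>0$,
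\begin{equation}\label{hit}
\P_v\{u(0)\text{ has a zero in }[0,r]\}\le\P_v\{|u(0,0)|\le r^{\alpha-\eps}\}+O(r^q).
\end{equation}
A union bound now gives $\alpha\vartheta\le1$.
\end{proof}

We define
\[
\kappa:=\alpha\vartheta\in[0,1].
\]

\subsection{Lower bounds}

Given $M$, $M'$, and $L$, consider the random variable
\[
\Phi:=\1_{\{K_L\le M'\}}\Big(1-\sup_{|y|\le1/\rho_L}\big(|v_L(y)|-M(1+|y|^a)\big)^+\Big)^+.
\]
Let $\Phi^d$ denote the same quantity, computed from the same initial function and the forcing $\xi\1_{\{|x|<d/2\}}$.

\begin{lemma}\label{lem:step}
For every $\eps>0$ and all sufficiently large $M$, there exist $M'$, $L$, and $C$ such that for every $v\in\D_{M+1}$:
\begin{compactenum}[\rm(i)]
\item $\E_v\Phi\ge2^{-(\vartheta+\eps)L}$;
\item $v_L\in\D_{M+1}$ on the event $\{\Phi>0\}$;
\item $\E_v|\Phi-\Phi^d|\le Cd^{-c}$ for all $d\ge1$.
\end{compactenum}
\end{lemma}

\begin{proof}
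For small $\delta$ and large $M$, Lemma \ref{lem:chain} and Proposition \ref{pr:theta} give $\beta_M(L)\ge2^{-(\vartheta L+1)/(1-2\delta)}$ for all $L$. Apply \eqref{KL} and Lemma \ref{lem:Harnack} to the event that $|v_L(y)|\le M(1+|y|^a)$ for all $|y|\le1/\rho_L$. We obtain $M'$ and $c$, both independent of $L$, such that $\E_v\Phi\ge c\,\beta_M(L)^{1/(1-\delta)}$ for all $v\in\D_{M+1}$. This proves (i) for all large $L$.

If $K_L\le M'$, then $u(-\tau_L)\in\D_\Lambda$, where $\Lambda$ does not depend on $L$. For $|y|\ge1/\rho_L$ it follows that $|v_L(y)|\le2\Lambda2^L\rho_L^a|y|^a$. This is at most $|y|^a$ when $L$ is large, because $(m+1)a>1$. So (ii) holds. Now fix $L$.

Let $u^d$ and $K_L^d$ correspond to the restricted noise. Then $K_L^d\le K_L$, and $\P\{K_L^d\le M'<K_L\}\lesssim d^{-c}$ by the first line of \eqref{noise}. If $K_L\le M'$, then both solutions stay in $\D_\Lambda$ up to time $-\tau_L$. In that case apply \eqref{Kato}, with $f=0$, to $\eta_0$ multiplied by a smooth cutoff at distance of order $d$. The terms in which the cutoff is differentiated contribute $O(d^{-4})$. By Gronwall's lemma, $\int_{-2}^2|u-u^d|(-\tau_L)\lesssim d^{-4}$. Both profiles satisfy a uniform H\"older bound, so their uniform distance on $[-1,1]$ is $O(d^{-c})$. This proves (iii).
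\end{proof}

\begin{proposition}\label{pr:LB}
Let $v$ be constant. Then $\P_v\{|u(0,0)|\le s\}\ge s^{\vartheta+o(1)}$ as $s\downarrow0$. If $\kappa<1$, then also $\dimh\{x:u(0,x)=0\}\ge1-\kappa$, $\P_v$-a.s.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:step} with $M\ge|v|$. Let $\Phi_k(x)$ be the value of $\Phi$ for the solution $(t,y)\mapsto2^{kL}u(\tau_{kL}t,x+\rho_{kL}y)$, $t\ge-1$. Let $\mathscr G_k$ be generated by the noise up to time $-\tau_{kL}$. If $\Phi_0(x),\dots,\Phi_{k-1}(x)$ are all positive, then this rescaled solution starts in $\D_{M+1}$, and so $\E[\Phi_k(x)\mid\mathscr G_k]\ge2^{-(\vartheta+\eps)L}$.

Consequently, $\P_v\{v_{nL}\in\D_{M+1}\}\ge2^{-(\vartheta+\eps)nL}$. On that event, Proposition \ref{pr:exist} gives $|u(0,0)|\le C2^{-nL}$ with conditional probability at least $1/2$. This proves the first assertion.

For the second, consider the mean-one martingales
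\[
Y_n(x):=\prod_{k=0}^{n-1}\frac{\Phi_k(x)}{\E[\Phi_k(x)\mid\mathscr G_k]},
\]
which are set to zero once a numerator vanishes. Let $x,x'\in[0,1]$ and $d_k:=|x-x'|/\rho_{kL}$. On the event $\{Y_k(x)Y_k(x')>0\}$,
\[
\frac{\E[\Phi_k(x)\Phi_k(x')\mid\mathscr G_k]}{\E[\Phi_k(x)\mid\mathscr G_k]\,\E[\Phi_k(x')\mid\mathscr G_k]}\le
\begin{cases}2^{(\vartheta+\eps)L}&\text{if }d_k\le1,\\ 1+Cd_k^{-c}&\text{if }d_k>1.\end{cases}
\]
The second bound follows from Lemma \ref{lem:step}(iii), because the two localized variables use disjoint parts of the noise and are conditionally independent. We multiply over $k$ to find that
\[
\E[Y_n(x)Y_n(x')]\lesssim|x-x'|^{-\kappa-\eps},\quad\text{uniformly in }n.
\]
Take $\eps<1-\kappa$. The measure-valued martingale $Y_n(x)\,\d x$ on $[0,1]$ converges weakly a.s. Its limit has mean total mass one and finite energy of every order below $1-\kappa-\eps$. If $Y_n(x)>0$, then $|u(-\tau_{nL},x)|\le(M+1)2^{-nL}$. By continuity, the limit is carried by the zeros of $u(0)$. Frostman's theorem \cite{Mattila} shows that the zero set has dimension at least $1-\kappa-\eps$ with positive probability. By ergodicity that probability is one.
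\end{proof}

\section{A nearly stationary measure}\label{sec:nu}

We return to the original time variable and take $u_0=0$. Both $u$ and $\xi$ are extended by zero to negative times. By \eqref{selfsim}, $\P\{|u(t,0)|\le\ell\}=\Pi(\ell t^{-1/(m+3)})$. This equals $t^{-\lambda+o(1)}$ as $t\to\infty$, where $\lambda:=\vartheta/(m+3)\in[0,1)$.

We average over time with a weight that just compensates for this decay; the device is similar to Patterson's \cite{Patterson}. Given $\delta\in(0,1)$, define
\[
\omega(t):=\min\{t^{\lambda+\delta},\,T^{2\delta}t^{\lambda-\delta}\},\qquad Z:=\int_1^\infty\P\{|u(t,0)|\le1\}\,\omega(t)\,\frac{\d t}t.
\]
The number $Z$ is finite and tends to infinity with $T$. Choose $T$ so that $Z\ge\delta^{-4}$. We have $|t\omega'/\omega-\lambda|\le\delta$, and $\omega(t)\le t^2$ and $\omega(bt)\le b^2\omega(t)$ for $b,t\ge1$. For a process $Y$, set
\[
\nu(Y):=\frac1Z\int_1^\infty\E(Y_t)\,\omega(t)\,\frac{\d t}t.
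\]
If $f$ is a functional of the profile, then $\nu(f)$ refers to $Y_t=f(u(t))$. Thus $\nu\{|u(t,0)|\le1\}=1$.

Let $g$ be the standard normal density, and let $\K_t$ be the value of $\K$ for the noise before time $t$, with the origin moved to $(t,0)$. Define
\[
X_t:=\langle u(t),g\rangle,\qquad\Lambda_t:=1+|u(t,0)|+\K_t^N.
\]
Proposition \ref{pr:growth} shows that $\Lambda_t$ controls the local H\"older norms of $u(t)$, and that for all $s\ge1$,
\begin{equation}\label{control}
u(t)\in\D_{C\Lambda_t},\qquad|u(t-s,0)|\le Cs\Lambda_t,\qquad|X_t-u(t,0)|\le C\Lambda_t^{1-c}.
\end{equation}
The constants in the next two lemmas do not depend on $\delta$ or on $m\in[1,m_0]$.

\begin{lemma}\label{lem:tail}
For all $\ell,k\ge1$, we have $\nu\{\Lambda\le\ell\}\le C\ell^C$ and $\nu\{\Lambda\le\ell,\ \K\ge k\}\le C\ell^C\e^{-ck}$.
\end{lemma}

\begin{proof}
Let $s\ge0$ and $b:=(2\ell)^{m+3}$. If $t\ge2s\vee b$, then $\P\{|u(t-s,0)|\le\ell\}\le\P\{|u(t/b,0)|\le1\}$. A change of variables gives
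\begin{equation}\label{poly}
\nu\{|u(t-s,0)|\le\ell\}\le(2s\vee b)^2+b^2.
\end{equation}
The case $s=0$ proves the first bound.

Divide the past of $t$ into the intervals $[t-1,t]$ and $[t-2^i,t-2^{i-1}]$, $i\ge1$. Let $\K_t^{(0)},\K_t^{(1)},\dots$ be the values of $\K_t$ for the corresponding restrictions of the noise. By \eqref{noise}, $\|\K_t^{(i)}\|_*\lesssim2^{-2c_1i}$ for some $c_1>0$. If $\K_t\ge k$, then $\K_t^{(i)}\ge ck2^{-c_1i}$ for some $i$. The latter event has probability at most $C\exp(-ck2^{c_1i})$, and it is independent of $u(t-2^i,0)$. If also $\Lambda_t\le\ell$, then $|u(t-2^i,0)|\le C2^i\ell$ by \eqref{control}. Hence \eqref{poly} gives
\[
\nu\{\Lambda\le\ell,\ \K\ge k\}\le C\sum_{i\ge0}(2^i\ell)^C\exp(-ck2^{c_1i})\le C\ell^C\e^{-ck}.\qedhere
\]
\end{proof}

Summation over dyadic values of $\Lambda$ shows that for all $b,q\ge1$,
\begin{equation}\label{tight}
\nu\big(\Lambda^q;\ \Lambda\le b(1+\K^N)\big)\le C(b,q).
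\end{equation}
In particular $\nu(\Lambda;|u(t,0)|\le1)\le C$, and so there is a constant $\ell_0$ such that
\begin{equation}\label{half}
\nu\{\Lambda\le\ell_0\}\ge\tfrac12.
\end{equation}

Let $P_s$ denote the transition semigroup, and put $(S_Av)(x):=A^{-1}v(A^{m+1}x)$.

\begin{lemma}\label{lem:inv}
Fix $A,s>0$. Uniformly over measurable $f$ with values in $[0,1]$ and $\nu(f)<\infty$,
\[
|\nu(f\circ S_A)-A^\vartheta\nu(f)|+|\nu(P_sf)-\nu(f)|\lesssim\delta\,(1+\nu(f)).
\]
\end{lemma}

\begin{proof}
By \eqref{selfsim}, $S_Au(t)$ has the law of $u(t/A^{m+3})$. Also $\E P_sf(u(t))=\E f(u(t+s))$. Change variables accordingly. For $t\ge C/\delta$ we have
\[
\omega(A^{m+3}t)=A^\vartheta(1+O(\delta))\,\omega(t),\qquad\frac{\omega(t-s)}{t-s}=(1+O(\delta))\,\frac{\omega(t)}t.
\]
The smaller values of $t$ contribute $O(\delta^{-2}/Z)$.
\end{proof}

\begin{proposition}\label{pr:strict}
$0<\kappa<1$.
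\end{proposition}

\begin{proof}
Let $E$ be a Borel set of profiles that depends only on a bounded interval, with $\P\{u(1)\in E\}>0$. Choose $M$ so large that $\P\{u(1)\in E,\ \K_1\le M\}>0$ and $\nu(\D_M)\ge1/2$; the latter is possible by \eqref{control} and \eqref{half}. Lemma \ref{lem:Harnack} bounds $P_1\1_E$ from below on $\D_M$. By Lemma \ref{lem:inv},
\begin{equation}\label{pos}
\liminf_{\delta\downarrow0}\nu(E)>0.
\end{equation}

If $\kappa=0$, then Lemma \ref{lem:inv} gives $\nu\{1/A<|u(t,0)|\le A\}=O(\delta)$ for every $A>1$. By \eqref{pos}, $u(1,0)=0$ a.s. Stationarity and scaling then force $u\equiv0$, which is not a solution. So $\kappa>0$.

The zero set of $u(1)$ is a.s.\ nonempty, and by stationarity it is unbounded in both directions. Hence there exists $R$ such that \eqref{pos} applies to the set $E$ of profiles that have zeros in both $[-R,0]$ and $[0,R]$. Let $n(r):=\nu\{u(t)\text{ has a zero in }[0,r]\}$. If $u(t)$ has a zero in $[0,R]$, then Proposition \ref{pr:growth} gives $\Lambda_t\le C_R(1+\K_t^N)$. By \eqref{tight}, $n(R)$ stays bounded as $\delta\downarrow0$. Stationarity gives $n(2R)=2n(R)-\nu(E)$, whereas Lemma \ref{lem:inv} gives $n(2R)=2^\kappa n(R)+O(\delta)$. Therefore
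\[
(2-2^\kappa)\,n(R)=\nu(E)+O(\delta),
\]
and \eqref{pos} shows that $\kappa<1$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

We work under $\P_v$, with $v$ constant. It remains to relate the increments of $u(0)$ to its size. Say that an event that depends on $r$ is \emph{overwhelming} if its complement has probability $O(r^q)$ for every $q$ as $r\downarrow0$. Write $Y\preceq Y'$ if $\{Y\le r^{-\eps}Y'\}$ is overwhelming for every $\eps>0$. Define
\[
\Delta(x,r):=r^{1/2}\big(|u(0,x)|\vee r^\alpha\big)^{-(m-1)/2}.
\]

\begin{proposition}\label{pr:local}
Uniformly in $x\in\R$,
\[
\Delta(x,r)\preceq\frac1r\int_x^{x+r}|u(0,y+r)-u(0,y)|\,\d y\le\osc_{[x,x+2r]}u(0)\preceq\Delta(x,r).
\]
\end{proposition}

\begin{proof}
By stationarity we may take $x=0$. Put $B:=|u(0,0)|\vee r^\alpha$ and $\Delta:=\Delta(0,r)$. Since $\Delta=\min\{r^\alpha,\,r^{1/2}|u(0,0)|^{-(m-1)/2}\}$, the last inequality follows from \eqref{elem} and \eqref{moments}.

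We have $r^\alpha\le B\preceq1$. For each dyadic $A\in[r^\alpha,1/r]$, the noise of the rescaled solution \eqref{selfsim} has $\K\preceq1$. There are $O(\log(1/r))$ such $A$, so this holds for all of them at once. Choose $A\in[B,2B)$ and apply Proposition \ref{pr:growth} with $\ell=1$. Because $B^{m+1}\ge r$, we find that
\begin{equation}\label{box}
\sup\big\{|u(t,y)|:\ -r^2B^{1-m}\le t\le0,\ 0\le y\le2r\big\}\preceq B.
\end{equation}

Fix $\delta\in(0,1)$ and put $\rho:=r^{1+\delta}$. Take $n\asymp r^{-\delta}$ translates $\chi^1,\dots,\chi^n$ of $\chi_\rho$ with disjoint supports in $(0,r)$, and let $g_j:=\chi^j(\cdot-r)-\chi^j$. For $0<s<1$,
\[
\langle u(0),g_j\rangle=G_j(s)+\int_{-s}^0\langle\varphi(u(t)),g_j''\rangle\,\d t,
\qquad G_j(s):=\langle u(-s),g_j\rangle+\int_{(-s,0)\times\R}g_j\,\d\xi.
\]
Given the past at time $-s$, the $G_j(s)$ are independent Gaussian variables with variance of order $s/\rho$. So $\max_j|G_j(s)|\ge(s/\rho)^{1/2}$ outside an event of probability $\e^{-cn}$. On an overwhelming event this holds simultaneously for all dyadic $s\in[r^{m+5},r]$.

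Now choose the largest dyadic $s\le r^\delta\rho^2B^{1-m}$. By \eqref{elem}, \eqref{moments}, and \eqref{box},
\[
\max_j\Big|\int_{-s}^0\langle\varphi(u(t)),g_j''\rangle\,\d t\Big|\preceq s\rho^{-2}B^{(m-1)/2}\rho^{1/2}\le r^{\delta/2}(s/\rho)^{1/2}.
\]
Hence, on an overwhelming event, $|\langle u(0),g_j\rangle|\ge\frac12(s/\rho)^{1/2}\gtrsim r^\delta\Delta$ for some $j$. On the other hand,
\[
|\langle u(0),g_j\rangle|\lesssim\rho^{-1}\int_0^r|u(0,y+r)-u(0,y)|\,\d y.
\]
Since $\delta$ is arbitrary, the first inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Proposition \ref{pr:strict} shows that $\kappa\in(0,1)$. Part (a) is contained in Propositions \ref{pr:theta} and \ref{pr:LB}.

By stationarity, $\E(|u(0,r)-u(0,0)|^q)$ is the mean of
\[
I:=\frac1r\int_0^r|u(0,y+r)-u(0,y)|^q\,\d y.
\]
Proposition \ref{pr:local} gives $\Delta(0,r)^q\preceq I\preceq\Delta(0,r)^q$. For the lower bound we use Jensen's inequality when $q\ge1$, and $|f|^q\ge|f|(\sup|f|)^{q-1}$ when $q<1$. The exceptional events are negligible by \eqref{moments}. Part (a) and a dyadic decomposition yield
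\[
\E\,\Delta(0,r)^q=r^{q/2+o(1)}\max\big\{1,\ r^{\alpha(\vartheta-q(m-1)/2)}\big\}=r^{\min\{q/2,\ \alpha q+\kappa\}+o(1)}.
\]
This proves (b).

By Proposition \ref{pr:local} and the Borel--Cantelli lemma, almost surely,
\[
\osc_{[y,y+2r]}u(0)=r^{o(1)}\Delta(y,r)
\]
as $r\downarrow0$ through dyadic values, uniformly for $y\in r\mathbb Z$ in bounded sets. Let $x\in\R$ and $|y-x|\le4r$. If $u(0,x)\ne0$, then $\Delta(y,r)\asymp r^{1/2}$. If $u(0,x)=0$, then $|u(0,y)|\le r^{\alpha+o(1)}$ by \eqref{moments}, and so $\Delta(y,r)=r^{\alpha+o(1)}$. This determines $\mathfrak h(x)$ for every $x$.

Propositions \ref{pr:LB} and \ref{pr:strict} give $\dimh\mathscr Z\ge1-\kappa$. By \eqref{hit} and (a), the expected number of dyadic intervals of length $r$ that meet $\mathscr Z\cap[0,1]$ is at most $r^{\kappa-1+o(1)}$. So the upper Minkowski dimension of that set is at most $1-\kappa$ a.s. By stationarity, $\dimp\mathscr Z\le1-\kappa$. This completes the proof of (c).
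\end{proof}

\section{Proof of Theorem \ref{th:exp}}\label{sec:exp}

We use the notation of Section \ref{sec:nu}, with $m_0=2$. Let
\[
\sigma^2:=\int g^2=\frac1{2\sqrt\pi},\qquad F(x):=\exp\Big(-\frac{\alpha x^2}{2\sigma^2}\Big).
\]
If $b$ is large and $\Lambda>b(1+\K^N)$, then \eqref{control} gives $|X|\ge\Lambda/2$, whence $F(X)\le\e^{-c\Lambda^2}$. Thus Lemma \ref{lem:tail}, \eqref{tight}, and \eqref{half} show that, uniformly in $m$ and $\delta$,
\begin{equation}\label{UI}
\nu(F(X))\ge c\qquad\text{and}\qquad\nu(F(X)\Lambda^q)\le C_q\quad\text{for all }q\ge0.
\end{equation}
Let $\mu$ be the probability measure $\mu(Y):=\nu(F(X)Y)/\nu(F(X))$. The following identity expresses $\vartheta$ in terms of $\mu$.

\begin{lemma}\label{lem:identity}
Uniformly in $m\in[1,2]$,
\[
\vartheta-1=\sigma^{-2}\mu\Big(X\,\big\langle|u|^{m-1}u-u,\ g''\big\rangle\Big)+O(\delta).
\]
\end{lemma}

\begin{proof}
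We differentiate $h(t):=\E F(X_t)$ in two ways. It\^o's formula gives
\[
2h'(t)=\E\big[\sigma^2F''(X_t)+F'(X_t)\langle|u(t)|^{m-1}u(t),g''\rangle\big].
\]
Let $z:=(m+3)/(m+1)$. By \eqref{selfsim}, $X_{b^zt}$ has the same law as $b^\alpha\int u(t,y)\,b\,g(by)\,\d y$. Differentiate at $b=1$ and use $(yg)'=-g''$ to find that
\[
zt\,h'(t)=\E\big[F'(X_t)\big(\alpha X_t-\langle u(t),g''\rangle\big)\big].
\]
Since $\sigma^2F''+\alpha xF'=-\alpha F$, the sum of these identities is
\[
(2+zt)\,h'(t)=-\alpha h(t)-\alpha\sigma^{-2}\,\E\big[F(X_t)X_t\langle|u(t)|^{m-1}u(t)-u(t),g''\rangle\big].
\]
Integrate against $\omega(t)\,\d t/(Zt)$ over $[1,\infty)$, and integrate by parts on the left. The boundary term at infinity vanishes along a sequence, because $\nu(F(X))<\infty$. For $t\ge1/\delta$ we have $(2\omega/t+z\omega)'=(z\lambda+O(\delta))\,\omega/t$. The range $t\le1/\delta$ and the boundary term at $1$ contribute $O(\delta^{-2}/Z)$. Since $z\lambda=\alpha\vartheta$, the left side becomes $-\alpha\vartheta\,\nu(F(X))+O(\delta)$. Divide by $-\alpha\,\nu(F(X))$ to finish.
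\end{proof}

From now on $\delta:=(m-1)^2$. The functions $(|v|^{m-1}v-v)/(m-1)$ are bounded by $C(1+|v|^3)$ and converge locally uniformly to $v\log|v|$ as $m\downarrow1$. By Lemma \ref{lem:identity} and \eqref{UI}, $\vartheta=1+O(m-1)$. To find the coefficient we identify the limit of $\mu$. Put $w:=2\sigma^2=\pi^{-1/2}$.

\begin{lemma}\label{lem:limit}
As $m\downarrow1$, the law of the profile under $\mu$ converges weakly in $C(\R)$ to the law of
\[
U(y):=X_*+B(y)-\langle B,g\rangle.
\]
Here $B$ is a two-sided standard Brownian motion, and $X_*$ is an independent centered normal variable with variance $w$.
\end{lemma}

\begin{proof}
By \eqref{UI} and Proposition \ref{pr:growth}, the joint laws of the profile and $\Lambda$ are tight. Let $\mu_1$ be a subsequential limit law of the profile. It is carried by functions of sublinear growth. Let $\Psi$ be a continuous function of finitely many values of the profile, with $0\le\Psi\le1$, and put $f(v):=F(\langle v,g\rangle)\Psi(v)$. Fix $s>0$ and $A:=(1+s)^{1/4}$. Two applications of Lemma \ref{lem:inv} give $\nu(f)=A^\vartheta\nu((P_sf)\circ S_{1/A})+O(\delta)$. That is,
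\[
\mu(\Psi)=\int\frac{A^\vartheta P_sf(S_{1/A}v)}{F(\langle v,g\rangle)}\,\mu(\d v)+O(\delta).
\]
Recall that $\vartheta\to1$, and that solutions depend continuously on $m$ and the initial function. Skorokhod's representation and Fatou's lemma yield
\begin{equation}\label{Fatou}
\mu_1(\Psi)\ge\int A\,\e^{\langle v,g\rangle^2/(2w)}\,\E\big[\e^{-\hat X^2/(2w)}\Psi(\hat u)\big]\,\mu_1(\d v).
\end{equation}
Here $\hat u$ is the solution at time $s$ of the \emph{linear} equation, started from $Av(\cdot/A^2)$, and $\hat X:=\langle\hat u,g\rangle$.

The variable $\hat X$ is Gaussian, with mean $A\langle v,g\rangle$ and variance $\int_0^s(4\pi(1+r))^{-1/2}\,\d r=w(A^2-1)$. It follows that
\[
\E\,\e^{-\hat X^2/(2w)}=A^{-1}\e^{-\langle v,g\rangle^2/(2w)}.
\]
So the integrand in \eqref{Fatou} equals $\E[\Psi(\hat u)\mid\hat X+X'=0]$, where $X'$ is an independent centered normal variable with variance $w$.

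Fix $v$ and let $s\to\infty$. Under this conditioning, $\hat X$ has mean $\langle v,g\rangle/A\to0$ and variance $w(1-A^{-2})\to w$. Consider $D(y):=\hat u(y)-\hat X$. The derivative of $y\mapsto\E\hat u(y)$ is $O((1+|y|)/A)$, so $\E D(y)\to0$. The centered part of $\hat u$ is stationary, with spectral density $(1-\e^{-sk^2})/(2\pi k^2)$. Therefore the covariance of $D$ converges to that of $B-\langle B,g\rangle$, and the covariance of $D(y)$ and $\hat X$ stays bounded.

The variable $\hat X+X'$ has mean $O(A)$ and variance $wA^2$. Hence the conditioning changes the mean and the covariance of $D$ by $o(1)$, and makes $D$ and $\hat X$ asymptotically uncorrelated. So the integrand in \eqref{Fatou} tends to $\E\Psi(U)$. Fatou's lemma gives $\mu_1(\Psi)\ge\E\Psi(U)$. The same applies to $1-\Psi$, and equality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exp}]
Lemmas \ref{lem:identity} and \ref{lem:limit}, with the uniform integrability provided by \eqref{UI}, show that
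\[
c_*:=\lim_{m\downarrow1}\frac{\vartheta-1}{m-1}=\sigma^{-2}\int\E\big[X_*U(y)\log|U(y)|\big]\,g''(y)\,\d y.
\]
If $G'$ is an independent copy of $G$, then the variance of $B(y)-\langle B,g\rangle$ is
\[
\E|y-G|-\tfrac12\E|G-G'|=\psi(y)-w.
\]
So $U(y)$ has variance $\psi(y)$, and its covariance with $X_*$ is $w=2\sigma^2$. Gaussian integration by parts gives
\[
\E\big[X_*U(y)\log|U(y)|\big]=w\,\E\big[1+\log|U(y)|\big]=\sigma^2\log\psi(y)+\text{const}.
\]
Because $\int g''=0$, we obtain $c_*=\int g''\log\psi$. Integrating by parts once, and then a second time, gives
\[
c_*=\E\Big[\frac{G\psi'(G)}{\psi(G)}\Big]\qquad\text{and}\qquad c_*=\E\Big[\frac{\psi''(G)}{\psi(G)}\Big]-J.
\]
A direct computation shows that $\psi(y)=y\psi'(y)+\psi''(y)$. Adding the two expressions, we find that $2c_*=1-J$. Consequently,
\[
\kappa(m)=\frac{\vartheta}{m+1}=\frac12+\Big(\frac{c_*}2-\frac14\Big)(m-1)+o(m-1)=\frac12-\frac J4\,(m-1)+o(m-1).\qedhere
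\]
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BDR} V. Barbu, G. Da Prato, and M. R\"ockner, \emph{Stochastic Porous Media Equations}, Lecture Notes in Math.\ 2163, Springer, 2016.

\bibitem{Bernard} M. Bernard, \emph{Fluctuations and multifractality in stochastic models of interface growth and population dynamics}, Ph.D.\ thesis, ENS--PSL, 2026. arXiv:2609.34468.

\bibitem{BFLR} M. Bernard, A. A. Fedorenko, P. Le Doussal, and A. Rosso, Stochastic porous-medium equation in one dimension, \emph{Phys.\ Rev.\ E} \textbf{112} (2025), L043501. arXiv:2501.10975.

\bibitem{DGG} K. Dareiotis, M. Gerencs\'er, and B. Gess, Porous media equations with multiplicative space-time white noise, \emph{Ann.\ Inst.\ H.\ Poincar\'e Probab.\ Statist.} \textbf{57} (2021). arXiv:2002.12924.

\bibitem{FP} U. Frisch and G. Parisi, On the singularity structure of fully developed turbulence, in \emph{Turbulence and Predictability in Geophysical Fluid Dynamics and Climate Dynamics}, North-Holland, 1985.

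\bibitem{HK} J. Huang and D. Khoshnevisan, On the multifractal local behavior of parabolic stochastic PDEs, \emph{Electron.\ Commun.\ Probab.} \textbf{22} (2017). arXiv:1704.08334.

\bibitem{KKM} D. Khoshnevisan, K. Kim, and C. Mueller, Small-ball constants, and exceptional flat points of SPDEs, \emph{Electron.\ J.\ Probab.} \textbf{29} (2024).

\bibitem{KKX1} D. Khoshnevisan, K. Kim, and Y. Xiao, Intermittency and multifractality: A case study via parabolic stochastic PDEs, \emph{Ann.\ Probab.} \textbf{45} (2017). arXiv:1503.06249.

\bibitem{KKX2} D. Khoshnevisan, K. Kim, and Y. Xiao, A macroscopic multifractal analysis of parabolic stochastic PDEs, \emph{Comm.\ Math.\ Phys.} \textbf{360} (2018). arXiv:1705.05972.

\bibitem{KL} D. Khoshnevisan and C. Y. Lee, Points of slow growth for parabolic SPDEs, 2025. arXiv:2512.15177.

\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov, and N. N. Ural'ceva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer.\ Math.\ Soc., 1968.

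\bibitem{Mattila} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge Univ.\ Press, 1995.

\bibitem{MW} L. Mytnik and V. Wachtel, Multifractal analysis of superprocesses with stable branching in dimension one, \emph{Ann.\ Probab.} \textbf{43} (2015). arXiv:1212.0340.

\bibitem{OW} F. Otto and H. Weber, H\"older regularity for a non-linear parabolic equation driven by space-time white noise, 2015. arXiv:1505.00809.

\bibitem{Patterson} S. J. Patterson, The limit set of a Fuchsian group, \emph{Acta Math.} \textbf{136} (1976), 241--273.

\bibitem{Simon} L. Simon, Schauder estimates by scaling, \emph{Calc.\ Var.\ Partial Differential Equations} \textbf{5} (1997), 391--407.

\bibitem{TW} M. Tempelmayr and H. Weber, A priori bounds for stochastic porous media equations via regularity structures, 2025. arXiv:2507.03575.

\bibitem{Vazquez} J. L. V\'azquez, \emph{The Porous Medium Equation: Mathematical Theory}, Oxford Univ.\ Press, 2007.

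\bibitem{Wang} F.-Y. Wang, Harnack inequality and applications for stochastic generalized porous media equations, \emph{Ann.\ Probab.} \textbf{35} (2007), 1333--1350.

\end{thebibliography}
\end{document}
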